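\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\Om}{\Omega}
\newcommand{\we}{\wedge}
\newcommand{\ot}{\otimes}
\newcommand{\sub}{\subset}
\newcommand{\wt}{\widetilde}
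\newcommand{\ov}{\overline}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dv}{\operatorname{div}}

\title{Action-angle variables on log symplectic varieties\\ from rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify irreducible log symplectic varieties with nonempty log canonical boundary up to generically finite symplectic
correspondences. In dimension $2r$ each of them is equivalent to $(\GG_m\times G)^r$, where $G$ is an elliptic curve or $\GG_m$.
In particular, each of them is completely integrable by algebraic functions. More generally, we give a necessary and sufficient
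Hodge-theoretic condition for a log symplectic form to have this normal form. The coordinates are constructed from free rational curves,
so no modular interpretation of the variety is needed.
\end{abstract}

\section{Introduction}

Recall that a Poisson structure $\Pi$ on a smooth projective variety $X$ of dimension $2r$ is called {\it log symplectic} if $\Pi^r$ vanishes
along a reduced anticanonical divisor $D$. Its inverse $\si$ is then a $2$-form with logarithmic poles along $D$ (see \cite{Goto}).
Important examples are the Feigin-Odesskii brackets $q_{n,k}(C)$ on $\PP^{n-1}$ with $\gcd(n,k+1)=1$, where $C$ is an elliptic curve \cite{FO95}.

These brackets are closely tied to integrable systems. Odesskii and Rubtsov found commuting families in elliptic algebras \cite{OR}.
Hua and Polishchuk \cite{HP} showed that $C$ can be recovered from the bracket. They also included many of the brackets into bihamiltonian structures and asked
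about the resulting integrable systems. Polishchuk and Rains \cite{PR} then constructed bihamiltonian structures for all $(n,k)$.
There is also the {\it bosonization}, which expresses $q_{n,k}(C)$ through simpler brackets on auxiliary varieties (see \cite{Odesskii}, \cite{HP-Bos}).
All of these constructions start either from theta functions or from vector bundles on $C$.

Our aim is to show that both the elliptic curve and the integrability are general features of log symplectic geometry.
We allow $X$ to be singular and assume that the pair $(X,D)$ is log canonical. By analogy with compact symplectic manifolds, let us call $(X,D,\si)$
{\it irreducible} if $\si$ is the only $2$-form with logarithmic poles along $D$, up to a scalar. We prove that if $(X,D,\si)$ is irreducible and $D\neq 0$,
then over a finite extension of the function field of $X$ one has
\begin{equation}\label{normal-form}
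\si=\sum_{i=1}^r \frac{dz_i}{z_i}\we t_i^*\eta.
\end{equation}
Here $t_1,\ldots,t_r$ take values in a group $G$, which is either an elliptic curve or $\GG_m$, and $\eta$ is an invariant $1$-form on $G$.
We express this by saying that $X$ is {\it isogenous} to $(\GG_m\times G)^r$.
It follows that the dimension and the isogeny class of $(G,\eta)$ form a complete system of isogeny invariants (see Corollary \ref{classification-cor}).
It also follows that $X$ carries $r$ independent commuting algebraic functions, whose flows are linear in the variables $\log z_i$ (see Corollary \ref{integrable-cor}).

These statements come from a Torelli type theorem which does not assume irreducibility: $\si$ has the normal form \eqref{normal-form} if and only if
its cohomology class on a dense open subset comes from the Hodge structure $H^1(G)(-1)$ (see Theorem \ref{main-thm}).
For example, this condition holds for some $G$ whenever $X$ is a Fano manifold, $D$ is irreducible, and the general symplectic leaves in $D$ are algebraic
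(see Proposition \ref{leaves-prop}). We check that the brackets $q_{n,k}(C)$ above satisfy all of our assumptions (see Proposition \ref{FO-prop}).

For $r=1$ the normal form is a consequence of the classification of surfaces, and for $G=\GG_m$ it is given by the toric models of Gross, Hacking and Keel \cite[Prop.\ 1.3]{GHK}.
The two possibilities for $G$ match the elliptic and the quantum torus cases in Artin's conjectural list of noncommutative surfaces \cite{Artin}.
In higher dimensions there is a local Torelli theorem of Matviichuk, Pym and Schedler \cite{MPS} for structures with normal crossing boundary,
but we do not know of an earlier classification of this kind.

The proof goes as follows. We take a family of free rational curves and fix the symplectic leaves in which they meet $D$.
By the residue theorem and a self-duality of the normal bundle, such curves sweep out a coisotropic subvariety, whose characteristic leaves are rationally connected.
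Releasing a suitable number of the boundary conditions, we get a symplectic torus action on a variety isogenous to $X$.
This variety is in general far from being Calabi-Yau. However, the torus action makes it isogenous to the normal torus bundle of a boundary stratum of $X$, and there the construction can be repeated.
The use of rational curves and residues to build correspondences preserving a volume form goes back to Voisin \cite{Voisin}. The self-duality is familiar from the study
of rational curves on symplectic and contact manifolds (see \cite{AV}, \cite{Kebekus}). Since the strata are singular, we rely on the recent theorem that a klt Fano variety has a free rational
curve in its smooth locus, proved by Xu \cite{Xu} and by Chen and Tseng \cite{CT}.

The integrals we get are algebraic functions, and it is natural to ask when they can be chosen to be rational on $X$ itself. We do not answer this question.
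We also leave open the classification when $(X,D)$ is not log canonical, where the group $\GG_a$ should appear, and when $\si$ fails the above Hodge-theoretic condition.

Here is the plan of the paper. Section \ref{setup-sec} contains the definitions and reduces the main theorem to three propositions.
In Section \ref{strata-sec} we pass from a torus action to a boundary stratum. In Section \ref{curves-sec}, which is the heart of the paper, we enlarge the torus using rational curves.
In Section \ref{max-rank-sec} we treat tori of rank $r$. Section \ref{examples-sec} gives the classification of irreducible pairs and the applications to Poisson manifolds.

\section{Log symplectic pairs and isogenies}\label{setup-sec}

We work over $\CC$. Varieties are irreducible, and cohomology has rational coefficients unless stated otherwise. For singularities of pairs we follow \cite{Kollar-sing}.

\subsection{Logarithmic forms of elliptic and trigonometric type}

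A rational $p$-form on a variety is {\it logarithmic} if on some smooth projective model it is a section of $\Om^p(\log\Sigma)$, where $\Sigma$ is a simple normal crossing (snc) divisor.
By \cite{Deligne}, logarithmic forms are closed, and those that are regular on a smooth variety $V$ are identified with $F^pH^p(V,\CC)$.
Pull-backs of logarithmic forms, their traces under generically finite maps, and their residues along divisors on any model are logarithmic.

Let $G$ be an elliptic curve or $\GG_m$, let $\ov{G}$ be its smooth compactification, and let $\eta\neq 0$ be an invariant $1$-form on $G$.
Note that $H^1(G)$ is a simple Hodge structure of weight $1$ or $2$.

\begin{definition}
(i) A {\it $G$-form} on a variety $Z$ is a $1$-form $q\cdot t^*\eta$, where $q\in\QQ$ and $t:Z\dra G$ is a rational map.

\noindent
(ii) A logarithmic $2$-form $\si$ on $Z$ is {\it of type $(G,\eta)$} if there is a dense smooth open subset $V\sub Z$, on which $\si$ is regular, and a morphism of mixed Hodge structures
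$$h:H^1(G)(-1)\to H^2(V)$$
whose complexification sends $[\eta]$ to $[\si]$.
\end{definition}

\begin{lemma}\label{type-lem}
(i) The $G$-forms and the forms of type $(G,\eta)$ are $\QQ$-vector spaces. Both properties are preserved by restriction to a general member of a covering family of subvarieties.
A form has one of these properties if and only if its pull-back under a dominant map has it.

\noindent
(ii) If $\al$ is a $G$-form and $f$ is a nonzero rational function, then $d\log f\we\al$ is of type $(G,\eta)$.
The residue of a form of type $(G,\eta)$ along any divisor is a $G$-form.

\noindent
(iii) A form of type $(G,\eta)$ which is regular on a smooth projective model is zero.
\end{lemma}

\begin{proof}
The $G$-forms regular on a smooth variety $V$ are exactly the images of $\eta$ under morphisms of mixed Hodge structures $H^1(G)\to H^1(V)$.
For an elliptic curve this is the universal property of the Albanese variety. For $\GG_m$ it holds because a logarithmic $1$-form with periods in $2\pi i\ZZ$ is $d\log$ of a unit.
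Now (i) and (ii) follow since pull-backs, traces, cup products and residues are morphisms of mixed Hodge structures. To descend along a dominant map, we restrict to a general multisection and take the trace.
In (iii) the class of the form lies in $W_2H^2(V)$, which meets the image of $h$ trivially.
\end{proof}

\subsection{The normal form}

\begin{definition}
(i) A {\it log symplectic pair} $(X,D,\si)$ consists of a normal projective variety $X$, a reduced divisor $D$ such that $(X,D)$ is log canonical, and a nondegenerate section $\si$ of $\Om^2_X(\log D)$
over the snc locus of $(X,D)$.

\noindent
(ii) Two varieties with rational $2$-forms, $(X,\si)$ and $(X',\si')$, are {\it isogenous} if there is a variety with dominant generically finite rational maps to $X$ and $X'$,
such that the pull-backs of $\si$ and $\si'$ agree.
\end{definition}

For a log symplectic pair of dimension $2r$ we have $\dv(\si^r)=-D$, so $K_X+D\sim 0$. By \cite[Thm.\ 1.5]{GKKP}, on a log resolution $\si$ has only logarithmic poles, and these lie over the non-klt locus.
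In particular, $\si$ is logarithmic. An isogeny amounts to an isomorphism between the algebraic closures of the function fields which matches the forms, so being isogenous is an equivalence relation.

\begin{theorem}\label{main-thm}
A log symplectic pair $(X,D,\si)$ of dimension $2r$ is isogenous to $(\GG_m\times G)^r$, equipped with the form \eqref{normal-form}, if and only if $\si$ is of type $(G,\eta)$.
\end{theorem}

\begin{example}
Let $X=\PP^2$ and let $D=C$ be a smooth cubic. Fix $c\in C$. A line through $c$ meets $C$ in two more points, $t$ and $t'$, and ordering them defines a double cover of $\PP^2$.
If $z$ is a coordinate on the line with a zero at $t$ and a pole at $t'$, then on this cover $\si=d\log z\we t^*\eta$, where $\eta=\Res_C\si$.
\end{example}

\begin{corollary}\label{integrable-cor}
If $\si$ is of type $(G,\eta)$, then there are $r$ algebraically independent algebraic functions on $X$ in involution, and their Hamiltonian flows are linear in the variables $\log z_i$.
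In particular, $X$ is covered by Lagrangian algebraic subvarieties.
\end{corollary}

\begin{proof}
Take the functions $x(t_1),\ldots,x(t_r)$, where $x$ is a nonconstant rational function on $G$, and the images of their common level sets.
\end{proof}

\begin{remark}
Some condition on the periods of $\si$ is needed for integrability. Consider the toric bracket $\{w_i,w_j\}=\lambda_{ij}w_iw_j$ on $\PP^{2r}$, with $(\lambda_{ij})_{i<j}$ linearly independent over $\QQ$.
Extend a monomial valuation of rational rank $2r$ to the algebraic closure of the function field. A subfield of transcendence degree $2$ contains two elements whose initial monomials are multiplicatively independent,
and these elements do not commute.
\end{remark}

The ``only if'' part of Theorem \ref{main-thm} is immediate from Lemma \ref{type-lem}. From now until the end of Section \ref{max-rank-sec} we fix a log symplectic pair $(X,D,\si)$ of dimension $2r$ and of type $(G,\eta)$.

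\begin{definition}\label{splitting-def}
A {\it splitting of rank $s$} is a variety $W$ with rational $1$-forms $\al_1,\ldots,\al_s$ and a rational $2$-form $\si_W$, such that $(X,\si)$ is isogenous to $\GG_m^s\times W$ with the form
\begin{equation}\label{split-form}
\sum_{i=1}^s d\log z_i\we\al_i+\si_W.
\end{equation}
\end{definition}

By Lemma \ref{type-lem}, $\si_W$ is then of type $(G,\eta)$, and $\al_i\in\QQ\cdot t_i^*\eta$ for some rational map $t=(t_1,\ldots,t_s):W\dra G^s$.
Since the form \eqref{split-form} is generically nondegenerate, we have $s\le r$, and the top form
$$\Om_W:=\al_1\we\ldots\we\al_s\we\si_W^{r-s}$$
is nonzero. In particular, $t$ is dominant. We call a splitting {\it regular} if $W$ is projective and $\QQ$-factorial, $t:W\to\ov{G}^s$ is a morphism, and there is a reduced divisor $\De$ such that $(W,\De)$ is dlt and
\begin{itemize}
\item[(R1)] $\dv(\Om_W)=-\De$;
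\item[(R2)] along every prime divisor $P\not\sub\De$ the forms $\al_i$ are regular, and $\Res_P\si_W\in\sum_i\QQ\cdot\al_i|_P$.
\end{itemize}

The proof of the theorem rests on the following three results.

\begin{prop}\label{regular-prop}
If there is a splitting of rank $s$, then there is a regular splitting of rank $s$.
\end{prop}

\begin{prop}\label{enlarge-prop}
If there is a regular splitting of rank $s<r$, then there is a splitting of rank greater than $s$.
\end{prop}

\begin{prop}\label{max-rank-prop}
If there is a regular splitting of rank $r$, then $(X,\si)$ is isogenous to $(\GG_m\times G)^r$ with the form \eqref{normal-form}.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main-thm}]
The variety $X$ itself is a splitting of rank $0$. Applying Propositions \ref{regular-prop} and \ref{enlarge-prop} in turn, we reach a regular splitting of rank $r$. Now we apply Proposition \ref{max-rank-prop}.
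\end{proof}

\section{From torus actions to boundary strata}\label{strata-sec}

\subsection{Strata of dlt models}

We need two standard facts about dlt pairs. A {\it stratum} of such a pair is either the variety itself or a component of an intersection of boundary components.

\begin{lemma}\label{dlt-model-lem}
Let $(Z,B)$ be a projective log canonical pair, where $B$ is reduced and $-B$ is the divisor of a top form $\Om$. Let $\wt{Z}\to Z$ be a projective log resolution, and let $F$ be the sum of the exceptional divisors along which
$\Om$ has no pole. Then there is a $\QQ$-factorial dlt pair $(Z_1,B_1)$, projective and birational over $Z$, such that $\dv(\Om)=-B_1$, all exceptional divisors of $Z_1\to Z$ lie in $B_1$, and
$\wt{Z}\dra Z_1$ is an open embedding on $\wt{Z}\setminus F$.
\end{lemma}

\begin{proof}
Let $\wt{B}$ be the polar divisor of $\Om$ on $\wt{Z}$. Then $K_{\wt{Z}}+\wt{B}+F$ is linearly equivalent to an effective exceptional divisor with support $F$.
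By \cite[Thm.\ 1.8]{Birkar}, the minimal model program over $Z$ for this pair, with scaling of an ample divisor, terminates and contracts $F$. At each step all contracted curves lie in the image of $F$.
\end{proof}

\begin{lemma}\label{snc-lem}
Let $(Z,B)$ be a dlt pair, where $B$ is reduced with $\QQ$-Cartier components and $K_Z+B$ is Cartier. Let $W$ be a stratum, and let $\De\sub W$ be cut out by the components of $B$ not containing $W$.
Then $(W,\De)$ is dlt, and $(Z,B)$ is snc at every codimension one point of $W$.
\end{lemma}

\begin{proof}
We use induction on the codimension of $W$, the case $W=Z$ being clear. Let $S\supset W$ be a component of $B$. By adjunction (see \cite[Sec.\ 4.2]{Kollar-sing}), $S$ is normal and forms a dlt pair with the different.
The different is an integral divisor, since $K_Z+B$ is Cartier. At a codimension one point of $S$, either $(Z,B)$ is snc, or $Z$ has a cyclic quotient singularity of order $m>1$ and the different has coefficient $1-1/m$.
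So the second case does not occur, and the different is $(B-S)|_S$. Thus, the induction assumption applies to $S$.

Let $x$ be a general point of a divisor in $W$. We know that $(S,(B-S)|_S)$ is snc at $x$, so it remains to see that $S$ is Cartier at $x$.
Consider the index one cover associated with $S$ near $x$. It has a single point over $x$. The preimage of $S$ is normal, because $(Z,S)$ is plt, and it is \'etale over $S$ in codimension one.
By purity it is \'etale over $S$, so the cover is trivial.
\end{proof}

\subsection{Initial forms}

Let $K$ be a function field of dimension $n$, and let $v$ be a real valuation of $K$ of rational rank $s$, with the residue field of transcendence degree $n-s$.
By \cite[Lem.\ 3.6, Prop.\ 3.7]{JM}, there are arbitrarily high smooth models with an snc divisor $\Sigma$, such that $v$ is centered at the generic point of a codimension $s$ stratum $W$ and is monomial
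in the local equations $y_1,\ldots,y_s$ of $\Sigma$. The associated graded ring is
$$\operatorname{gr}_vK=\CC(W)[y_1^{\pm1},\ldots,y_s^{\pm1}].$$
Restricting a section $\omega$ of $\Om^p(\log\Sigma)$ to $W$, we get a $\GG_m^s$-invariant form $\operatorname{in}_v\omega$ on $\GG_m^s\times W$.
This operation has an intrinsic description. Logarithmic vector fields preserve the filtration defined by $v$, so for $v(g)\ge 0$ the operation sends
$$g\cdot d\log f_1\we\ldots\we d\log f_p\ \mapsto\ \ov{g}\cdot d\log(\operatorname{in}_vf_1)\we\ldots\we d\log(\operatorname{in}_vf_p),$$
where $\ov{g}$ is the image of $g$ in the residue field. Hence, it commutes with finite extensions of $(K,v)$.

\begin{proof}[Proof of Proposition \ref{regular-prop}]
\noindent
{\bf Step 1.} Let $W'$ be a splitting of rank $s$. Set $K=\CC(X)$ and $K'=\CC(W')(z_1,\ldots,z_s)$, and let $L$ be a common finite extension on which the two forms agree.
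Take the monomial valuation $v$ on $K'$ which is trivial on $\CC(W')$ and has rationally independent values on $z_1,\ldots,z_s$. Extend it to $L$ and restrict it to $K$.
The fraction field of $\operatorname{gr}_vL$ is finite over those of $\operatorname{gr}_vK$ and $\operatorname{gr}_vK'$, and the form \eqref{split-form} is its own initial form.
Therefore, $(X,\si)$ is isogenous to $(\GG_m^s\times W,\operatorname{in}_v\si)$, where $W$ is the center of $v$ on a suitable log resolution $\wt{X}$ of $(X,D)$.
Here we take $\Sigma$ to contain the exceptional locus and the preimage of $D$.

Each $\operatorname{in}_vz_i$ is a monomial in $y_1,\ldots,y_s$ with rational exponents, multiplied by an algebraic function on $W$. So $\operatorname{in}_v\si$ has no terms $d\log y_i\we d\log y_j$, and we can write
$$\operatorname{in}_v\si=\sum_i d\log y_i\we\al_i+\si_W.$$
This is a new splitting of rank $s$.

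\medskip

\noindent
{\bf Step 2.} Since $\operatorname{in}_v\si$ is generically nondegenerate, $\si^r$ has a pole along each divisor $y_i=0$. By Lemma \ref{dlt-model-lem}, we can replace $W$ by the corresponding stratum of a $\QQ$-factorial dlt model $(X_1,D_1)$.
All exceptional divisors of $X_1\to X$ lie in $D_1$, so $(X_1,D_1,\si)$ is again a log symplectic pair. Define $\De$ as in Lemma \ref{snc-lem}.

Let $P\sub W$ be a prime divisor. By Lemma \ref{snc-lem}, $(X_1,D_1)$ is snc at the generic point of $P$. Write $y_i=g_iy'_i$, where $y'_i$ are local equations at this point for the components of $D_1$ containing $W$.
Then the forms $\al_i$ and $\si_W+\sum_i d\log g_i\we\al_i$ are regular sections of $\Om^\bullet_W(\log\De)$ along $P$. By nondegeneracy of $\si$, the form $\Om_W$ generates $\omega_W(\De)$ along $P$.
This proves (R1) and (R2).

\medskip

\noindent
{\bf Step 3.} Conditions (R1) and (R2) persist on any modification of $W$ whose exceptional divisors are poles of $\Om_W$. So by Lemma \ref{dlt-model-lem} we can assume that $W$ is $\QQ$-factorial.
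If $G$ is an elliptic curve, then $t$ is a morphism, since $W$ has rational singularities.

Let $G=\GG_m$. By (R2), the divisor of $t_1$ is supported on $\De$. An exceptional divisor of the normalized graph of $t_1:W\dra\PP^1$ maps onto a subvariety of codimension $2$, which lies both in the zero divisor and in the polar divisor of $t_1$.
At the generic point of this subvariety $(W,\De)$ is snc and $t_1$ is a monomial times a unit. So the exceptional divisor comes from a weighted blow up of a stratum, and it is a pole of $\Om_W$.
We apply Lemma \ref{dlt-model-lem} to the normalized graph and repeat the argument for $t_2,\ldots,t_s$.
\end{proof}

\section{Torus actions from rational curves}\label{curves-sec}

\subsection{Isotropic fibrations with rationally connected fibers}

\begin{lemma}\label{fibration-lem}
Let $q:Z\dra B$ be a dominant map with rationally connected general fibers, and let $\omega$ be a form of type $(G,\eta)$ on $Z$ which vanishes on these fibers. Then after a generically finite base change one has
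$$\omega=\sum_k d\log w_k\we q^*\ga_k+q^*\omega_B,$$
where $w_k\in\CC(Z)^*$, $\ga_k$ are $G$-forms on $B$, and $\omega_B$ is a rational $2$-form on $B$.
\end{lemma}

\begin{proof}
We can assume that $q$ is smooth and projective, that $\omega$ has logarithmic poles along a relative snc divisor $\Sigma$, and that the components $\Sigma_j$ have connected fibers.
We work over the generic point of $B$. Let $(w_k)$ be a basis of the units on $Z\setminus\Sigma$ modulo $\CC(B)^*$. Since the fiber is rationally connected, the forms $d\log w_k$ are a basis of $H^0(\Om^1_{Z/B}(\log\Sigma))$.

The sheaf $\Om^2_Z(\log\Sigma)$ has a filtration with the quotients $q^*\Om^2_B$, $\Om^1_{Z/B}(\log\Sigma)\ot q^*\Om^1_B$ and $\Om^2_{Z/B}(\log\Sigma)$, and $\omega$ maps to zero in the last one.
This gives the required expression with some $1$-forms $\ga_k$. The residue of $\omega$ along $\Sigma_j$ is the pull-back of $\sum_k\ord_{\Sigma_j}(w_k)\ga_k$.
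The divisors of $w_k$ are linearly independent, so by Lemma \ref{type-lem} all $\ga_k$ are $G$-forms.
\end{proof}

\subsection{Rational curves with fixed boundary leaves}

A nonconstant map $f$ from $\PP^1$ to a smooth variety $V$ is {\it free} if $f^*T_V$ is globally generated. We use the following result, together with the basic properties of free curves from \cite[II.3]{Kollar-rat}.

\begin{theorem}[{\cite[Thm.\ 1.1]{Xu}, see also \cite[Cor.\ 6.2]{CT}}]\label{free-thm}
The smooth locus of a klt Fano variety of positive dimension contains a free rational curve.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{enlarge-prop}]
Let $(W,\De)$ be a regular splitting of rank $s<r$.

\medskip

\noindent
{\bf Step 1.} We first find free rational curves in the fibers of $t$. By (R2), the restriction of $\si_W$ to a general fiber of $t$ has no poles outside $\De$.
By (R1), it is nondegenerate as a logarithmic form on the snc locus of the fiber. We claim that $\De$ dominates $\ov{G}^s$. Otherwise the restriction would be a nonzero regular form on the smooth locus of a klt variety.
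It would then extend to a resolution by \cite[Thm.\ 1.5]{GKKP}, contrary to Lemma \ref{type-lem}(iii).

Thus, $K_W\sim-\De$ is not pseudo-effective over $\ov{G}^s$. By \cite[Cor.\ 1.3.3]{BCHM}, a minimal model program over $\ov{G}^s$ ends with a Mori fiber space, and we replace $W$ by it.
No divisors are extracted, so (R1) and (R2) still hold, and $t$ is still a morphism. We will not use the dlt property any more.
Theorem \ref{free-thm}, applied to a general fiber of the Mori fibration, gives a free curve in the smooth locus of $W$ which is contracted by $t$.

Let $W^\circ\sub W$ be the open subset where $W$ and $\De$ are smooth. A general deformation of our curve lies in $W^\circ$ and meets $\De$ transversally.
So we have a smooth variety $M$, \'etale over the space of free maps $\PP^1\to W^\circ$, such that the preimage of $\De$ under the smooth morphism
$$\ev:M\times\PP^1\to W^\circ$$
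consists of disjoint sections $p_1,\ldots,p_m$. Below we shrink $M$ whenever needed.

\medskip

\noindent
{\bf Step 2.} Let $f\in M$ be a general point, and let $Y$ be the fiber of $t:W^\circ\to\ov{G}^s$ containing the image of $f$. Then $f^*T_Y$ is globally generated, and
$H^0(f^*T_Y)\sub T_fM$ is the common kernel of the linearly independent forms $\al_1,\ldots,\al_s$. The bundle
$$\cE:=f^*T_Y(-\log\De)$$
is symplectic with respect to $\si_W$. Let $\ell'\sub f^*T_Y$ be the saturation of $T_{\PP^1}$, and set $\ell=\ell'\cap\cE$. By transversality,
$$N:=\cE/\ell\simeq f^*T_Y/\ell'.$$
So $N$ is globally generated. Since $\deg\ell'>0$, the natural map $H^0(f^*T_Y)\to H^0(N)$, $\xi\mapsto\ov{\xi}$, is surjective.

The subbundle $N_0:=\ell^\perp/\ell\sub N$ is symplectic. Let $\cP\sub\ell^\perp$ be the preimage of the sum of the summands of $N_0$ of positive degree, and set $a=\rk\cP\ge 1$.
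By self-duality of $N_0$, the subbundle $\cP$ is isotropic, and $\cP^\perp/\ell$ is the sum of the summands of nonnegative degree. Thus,
\begin{equation}\label{generation-eq}
H^0(N_0)\ \text{ generates }\ \cP^\perp/\ell,\qquad H^0(N_0(-x))\ \text{ generates }\ \cP/\ell\ \text{ away from }x,
\end{equation}
for every $x\in\PP^1$. Also $H^1(\cP^\perp/\ell)=0$, so the surjection $N\to\cE/\cP^\perp\simeq\cP^\vee$ induces a surjection
\begin{equation}\label{surjection-eq}
H^0(f^*T_Y)\to H^0(N)\to H^0(\cP^\vee).
\end{equation}

Let $\rho_i$ be the residue of $\ev^*\si_W$ along $p_i$. It is a $G$-form on $M$. For $\xi\in H^0(f^*T_Y)$, the $1$-form $\si_W(\xi,df(\cdot))$ on $\PP^1$ has at most simple poles at the points $p_i$, with the residues $-\rho_i(\xi)$, and no other poles.
This form vanishes if and only if its residues do. Hence,
\begin{equation}\label{residue-eq}
\rho_1(\xi)=\ldots=\rho_m(\xi)=0\quad\Longleftrightarrow\quad\ov{\xi}\in H^0(N_0).
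\end{equation}

\medskip

\noindent
{\bf Step 3.} The $G$-forms $\al_i$ and $\rho_i$ come from a map $M\to G^{s+m}$. We factor it into a smooth map $\Phi:M\to S$ with irreducible fibers $M_c$, followed by a generically finite map onto the image.
By \eqref{residue-eq},
$$T_fM_c=\{\xi\in H^0(f^*T_Y)\ |\ \ov{\xi}\in H^0(N_0)\}.$$
Let $Z\sub S\times W$ be the closure of the image of $(\Phi,\ev)$. Its general fiber $Z_c$ is swept out by the curves in $M_c$. By \eqref{generation-eq} and generic smoothness,
for general $(f,x)$ we have $T_{f(x)}Z_c=\cP_x^\perp$. So $Z_c$ is coisotropic in the fiber of $t$, and the kernel of $\si_W|_{Z_c}$ at $f(x)$ is $\cP_x$. These kernels define a foliation of rank $a$ on $Z$.

We claim that its general leaves are algebraic and rationally connected. Consider the maps $g\in M_c$ with $g(x)=f(x)$. They form a variety which is smooth at $f$, and its tangent space surjects onto $H^0(N_0(-x))$.
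By \eqref{generation-eq}, the differential of the evaluation map for this family at $(f,y)$ has the image $\cP_y$, for general $y$. The same is true at all $g$ near $f$.
So these curves sweep out an $a$-dimensional algebraic subvariety tangent to the foliation. It is the closure of a general leaf, it contains $f(\PP^1)$, and it is covered by rational curves through its general point $f(x)$. This proves the claim.

Thus, we get a dominant map $q:Z\dra B$ over $S$, whose general fibers are the closures of the leaves. Two general points of such a fiber are joined by a curve from $M$.
The map $M\times\PP^1\dra B$ factors through a dominant map $M\to B$, and the fiber $M_b$ through $f$ satisfies
\begin{equation}\label{Mb-eq}
T_fM_b=\{\xi\in H^0(f^*T_Y)\ |\ \ov{\xi}\in H^0(\cP/\ell)\}.
\end{equation}

\medskip

\noindent
{\bf Step 4.} We apply Lemma \ref{fibration-lem} to $q$ and to the pull-back of $\si_W$, and we make the same base change in $M$. Omitting pull-backs from the notation, we can write the result as
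\begin{equation}\label{Z-form-eq}
\si_W=\sum_{i=1}^s d\log g_i\we\al_i+\sum_{j=1}^l d\log u_j\we\be_j+\si_B,
\end{equation}
where $g_i\in\CC(Z)^*\ot\QQ$, $u_j\in\CC(Z)^*$, and $\be_j$ are $G$-forms on $B$. We choose such an expression with minimal $l$.
Then $u_1,\ldots,u_l$ are multiplicatively independent modulo $\CC(B)^*$, and $\al_1,\ldots,\al_s,\be_1,\ldots,\be_l$ are linearly independent over $\QQ$.

Let $\Gamma\sub M\times\PP^1$ be a prime divisor which dominates $M$ and is different from $p_1,\ldots,p_m$. Since $\ev$ is smooth, (R2) shows that the residue of $\si_W$ along $\Gamma$ lies in $\sum_i\QQ\al_i$.
By \eqref{Z-form-eq}, this residue equals $\sum_i\ord_\Gamma(g_i)\al_i+\sum_j\ord_\Gamma(u_j)\be_j$. As $\Gamma$ dominates $B$, we get $\ord_\Gamma(u_j)=0$.
So we can assume that all $u_j$ are units on $M\times\PP^1$ outside $p_1,\ldots,p_m$.

\medskip

\noindent
{\bf Step 5.} Now we prove the key point: the forms $\al_i$, $\be_j$ are linearly independent at a general point of $M$.

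The restriction of $d\log u_j$ to the fibers of $q$ defines a rational section $\theta_j$ of $\cP^\vee$. Let us check that it is regular. Consider the logarithmic differential of $\ev$ along our curve,
$$T_{M_b\times\PP^1}\bigl(-\log\textstyle\sum_i p_i\bigr)\big|_{\{f\}\times\PP^1}\to\cE.$$
By \eqref{Mb-eq}, its image lies in $\cP$ and surjects onto $\cP/\ell$. The image also contains $\ell$. At the points $p_i$ this holds by transversality, and at the other points it holds because $H^0(\ell')\sub T_fM_b$.
So the image is $\cP$. By Step 4, $d\log u_j$ is a regular functional on the source, and hence $\theta_j\in H^0(\cP^\vee)$.

The sections $\theta_j$ are linearly independent. Indeed, a relation between them restricts to a relation between the forms $d\log u_j$ on $\PP^1$.
These forms have integer residues, so some nontrivial monomial in $u_j$ would have no zeros or poles on a general curve from $M$. It would then be constant on the fibers of $q$, which is a contradiction.

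Next, we evaluate \eqref{Z-form-eq} on $\xi\in H^0(f^*T_Y)$ and on a vector tangent to $M_b\times\PP^1$. We find that, up to a sign, the map \eqref{surjection-eq} is given by
\begin{equation}\label{theta-eq}
\xi\mapsto\sum_{j=1}^l\be_j(\xi)\,\theta_j.
\end{equation}
This map is surjective and $\theta_j$ are linearly independent. Therefore, $(\theta_j)$ is a basis of $H^0(\cP^\vee)$, and $\be_1,\ldots,\be_l$ are linearly independent on $H^0(f^*T_Y)$. This proves our assertion.

The kernel of \eqref{theta-eq} is $T_fM_c$, so $\dim S=s+l$. Since $\dim Z_c=2r-2s-a$, we get
\begin{equation}\label{dim-eq}
\dim Z=\dim W+l-a.
\end{equation}

\medskip

\noindent
{\bf Step 6.} The bundle $\cP^\vee$ is globally generated, being a quotient of $N$. So after renumbering, $\theta_1,\ldots,\theta_a$ form a basis of $\cP^\vee_x$ for general $x$.
In other words, $u_1,\ldots,u_a$ are algebraically independent on a general fiber of $q$.
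The $G$-forms $\be_{a+1},\ldots,\be_l$ come from a map $B\dra G^{l-a}$, which is dominant by Step 5. Let $B'$ be a component of its general fiber, and let $Z'$ and $M'$ be the corresponding parts of $Z$ and $M$.

We claim that $Z'\to W$ is dominant. By Step 5, $M'$ dominates $G^s$, so it is enough to see that the vectors $\xi\in T_fM'\cap H^0(f^*T_Y)$ span $T_{f(x)}Y$.
These vectors include $T_fM_c$, which spans $\cP_x^\perp$. By \eqref{theta-eq}, they also span $T_{f(x)}Y/\cP_x^\perp\simeq\cP_x^\vee$. This proves the claim. By \eqref{dim-eq}, the map $Z'\to W$ is generically finite.

By \eqref{Z-form-eq}, the pull-back of the form \eqref{split-form} to $\GG_m^s\times Z'$ is
$$\sum_{i=1}^s d\log(z_ig_i)\we\al_i+\sum_{j=1}^a d\log u_j\we\be_j+\si_B|_{B'}.$$
The algebraic functions $z_ig_i$ and $u_1,\ldots,u_a$ form a transcendence basis over $\CC(B')$. Hence, $B'$ is a splitting of rank $s+a$.
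\end{proof}

\section{Splittings of maximal rank}\label{max-rank-sec}

For $s=r$ it remains to remove the term $\si_W$ by a change of the angle variables.

\begin{proof}[Proof of Proposition \ref{max-rank-prop}]
\noindent
{\bf Step 1.} The morphism $t:W\to\ov{G}^r$ is generically finite, and $\Om_W$ is the pull-back of an invariant volume form on $G^r$. By (R1), the open subset $t^{-1}(G^r)$ is disjoint from $\De$, and on it $t$ is \'etale in codimension one.
By purity, the normalization of $G^r$ in $\CC(W)$ is a finite \'etale cover of $G^r$. Such a cover is dominated by the multiplication by an integer.
Passing to this further cover and replacing $z_i$ by their rational powers, we can assume that $W=G^r$ and $\al_i=dt_i:=t_i^*\eta$. By (R2), there are $\QQ$-divisors $D_1,\ldots,D_r$ on $G^r$ such that
\begin{equation}\label{Di-eq}
\Res_P\si_W=\sum_i\operatorname{mult}_P(D_i)\cdot dt_i|_P
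\end{equation}
for every prime divisor $P\sub G^r$. Replacing $z_i$ by $z_if_i$, where $f_i\in\CC(G^r)^*\ot\QQ$, subtracts $\sum_i d\log f_i\we dt_i$ from $\si_W$. So we are free to move each $D_i$ in its $\QQ$-linear equivalence class.

If $G=\GG_m$, we can arrange that all $D_i$ are zero. Then $\si_W$ is a logarithmic form regular on the torus, so it is invariant. Thus, the form \eqref{split-form} is an invariant form on $\GG_m^{2r}$.
Writing $\eta=\lambda\, d\log w$, we see from Lemma \ref{type-lem}(ii) that its matrix is $\lambda$ times a rational matrix. A symplectic basis over $\QQ$ gives the required isogeny.
From now on $G=C$ is an elliptic curve.

\medskip

\noindent
{\bf Step 2.} For a nonzero $\nu\in\ZZ^r$ set $t_\nu=\sum_j\nu_jt_j:C^r\to C$. For any $\QQ$-divisor $\de$ on $C$, the substitution
\begin{equation}\label{move-eq}
(D_i)\mapsto(D_i+\nu_i\cdot t_\nu^*\de)
\end{equation}
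preserves \eqref{Di-eq}, since $\sum_i\nu_idt_i$ vanishes on the fibers of $t_\nu$.

Let $\kappa\cdot\eta\we\ov{\eta}$ be the class of a point on $C$, and write $[D_i]=\kappa\sum_{j,k}c_{ijk}\,dt_j\we d\ov{t}_k$. Then $c_{ijk}\in\End(C)\ot\QQ\sub\CC$ and $c_{ijk}=\ov{c}_{ikj}$.
On the complement of a subset of codimension $2$, the Gysin sequence gives $\sum_i[D_i]\we dt_i=0$. Restriction to this complement is injective on $H^3(C^r)$, so $c_{ijk}=c_{jik}$. Hence,
$$c_{ijk}=\ov{c}_{ikj}=\ov{c}_{kij}=c_{kji}=c_{jki}=\ov{c}_{jik}=\ov{c}_{ijk}.$$
So $(c_{ijk})$ is a rational symmetric tensor, and therefore a rational combination of the cubes $(\nu_i\nu_j\nu_k)$. Using \eqref{move-eq}, we can make all $D_i$ homologically trivial.

Now $D_i\sim_\QQ\sum_jt_j^*\de_{ij}$ for some $\QQ$-divisors $\de_{ij}$ of degree zero on $C$. If $\deg\de=0$, then \eqref{move-eq} changes the classes of $\de_{ij}$ by $\nu_i\nu_j\de$, and such matrices span all symmetric ones.
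Thus, we can assume that $D_i=\sum_{j>i}t_j^*\de_{ij}$. Since a regular $2$-form on $C^r$ has constant coefficients, we get
$$\si_W=\sum_{i<j}t_j^*\ga_{ij}\we dt_i,$$
where $\ga_{ij}$ is a logarithmic $1$-form on $C$ with the residue divisor $\de_{ij}$.

\medskip

\noindent
{\bf Step 3.} We claim that each $\de=\de_{ij}$ is $\QQ$-linearly trivial. We can assume that $\de\neq 0$. Restricting $\si_W$ to a general surface on which only $t_i$ and $t_j$ vary, we see that
the form $\ga_{ij}\boxtimes\eta$ on $C\times C$ is of type $(C,\eta)$. Let $h:H(-1)\to H^2(V)$ be the corresponding morphism, where $H=H^1(C)$.

The classes in $H^1(C\setminus\operatorname{Supp}\de)$ with the residue proportional to $\de$ form an extension
$$0\to H\to E\to\QQ(-1)\to 0.$$
By Abel's theorem, it splits if and only if $\de\sim_\QQ0$. The kernel of $E\ot H\to H^2(V)$ consists of divisor classes, so it is a proper substructure of $H\ot H$.
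Hence, the image of $E\ot H$ is an extension of $H(-1)$ by a nonzero quotient $Q$ of $H\ot H$. This image contains $h(\eta)$. As $H$ is simple, it contains the image of $h$, and $h$ splits the extension.

On the other hand, the class of this extension is the image of the class of $E$ under the map
$$\Ext^1(\QQ(-1),H)\to\Ext^1(\QQ(-1),Q\ot H^\vee)$$
induced by the nonzero morphism $H\to Q\ot H^\vee$. This morphism is a split embedding, because $H$ is simple and polarizable Hodge structures are semisimple. So $E$ splits, as claimed.

Thus, we can arrange that all $D_i$ are zero. Then $\si_W$ is regular on $C^r$, and so it vanishes by Lemma \ref{type-lem}(iii).
\end{proof}

\section{Classification and examples}\label{examples-sec}

\subsection{Irreducible log symplectic pairs}

We say that a log symplectic pair is {\it irreducible} if $\si$ spans the sections of $\Om^2_X(\log D)$ over the snc locus.

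\begin{corollary}\label{classification-cor}
Every irreducible log symplectic pair of dimension $2r$ with $D\neq0$ is isogenous to $(\GG_m\times G)^r$ with the form \eqref{normal-form}, for some $(G,\eta)$.
Two such pairs are isogenous if and only if they have the same dimension and there is an isogeny of the corresponding groups $\phi:G\to G'$ with $\phi^*\eta'\in\QQ\eta$.
\end{corollary}

\begin{proof}
Let $\wt{X}$ be a log resolution, and let $V\sub\wt{X}$ be the complement of the exceptional locus and of the preimage of $D$. Then $F^2H^2(V,\CC)=\CC\si$. Since $\si$ has a pole, we get $H^{2,0}(\wt{X})=0$.
So $W_2H^2(V)$ is spanned by divisor classes, and it restricts to zero on some dense open subset $V'\sub V$. The image of $H^2(V)$ in $H^2(V')$ can only have the Hodge types $(2,1)$, $(1,2)$ and $(2,2)$, and its $F^2$ is spanned by $\si$.
Hence, it is isomorphic to $H^1(G)(-1)$ for some $G$, and Theorem \ref{main-thm} applies.

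Suppose a nonzero form is both of type $(G,\eta)$ and of type $(G',\eta')$. The images of the two morphisms $h$ are simple and contain its class, so they coincide.
This gives an isomorphism of Hodge structures $H^1(G')\to H^1(G)$ sending $\eta'$ to $\eta$, and a multiple of it is induced by an isogeny $\phi$.
Conversely, if $\phi$ exists then the two types are the same, and we apply Theorem \ref{main-thm} again.
\end{proof}

\subsection{Poisson manifolds with algebraic boundary leaves}

For a smooth variety the type can be read off from the Poisson structure on $D$. Recall that the symplectic leaves in the smooth locus of $D$ are the leaves of the foliation defined by $\Res_D\si$.

\begin{prop}\label{leaves-prop}
Let $X$ be a smooth projective variety of dimension $2r$ with $H^0(X,\Om^2_X)=0$, for example, a Fano manifold. Let $\Pi$ be a generically nondegenerate Poisson structure on $X$, with the degeneracy divisor $D$, such that $(X,D)$ is log canonical. Set $\si=\Pi^{-1}$.

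\noindent
(i) If the residues of $\si$ along the components of $D$ are $G$-forms, then $(X,\si)$ is isogenous to $(\GG_m\times G)^r$.

\noindent
(ii) Assume that $D$ is irreducible and that some nonconstant rational function on $D$ is constant on the symplectic leaves. Then the assumption of (i) holds for some $(G,\eta)$, and $\ov{G}$ is the curve parametrizing the leaves.
\end{prop}

\begin{proof}
(i) Set $X^\circ=X\setminus\operatorname{Sing}D$ and $D^\circ=D\cap X^\circ$, and consider the Gysin sequence
$$H^2(X^\circ)\to H^2(X\setminus D)\to H^1(D^\circ)(-1)\to H^3(X^\circ).$$
The residue of $\si$ is the image of $\eta$ under a morphism $H^1(G)(-1)\to H^1(D^\circ)(-1)$. Its composition with the last arrow kills $\eta$, so this composition is zero.
Thus, the morphism factors through the cokernel of the first arrow. The space $H^2(X^\circ)=H^2(X)$ is spanned by divisor classes, so this cokernel maps to $H^2(V)$ for a small open subset $V$.
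Hence, $\si$ is of type $(G,\eta)$.

\noindent
(ii) The form $\rho=\Res_D\si$ is closed, so $\rho=g^*\ga$, where $g:D\dra\Gamma$ is a map to a smooth projective curve with irreducible general fibers, and $\ga$ is a logarithmic form on $\Gamma$.
Let $W$ be the strict transform of $D$ on a dlt model as in Lemma \ref{dlt-model-lem}. By Lemma \ref{snc-lem} and nondegeneracy of $\si$, the section $\rho$ of $\Om^1_W(\log\De)$ does not vanish along any divisor.

Every point $c\in\Gamma$ is the image of a prime divisor in $W$, as we see by pulling back a function with its only pole at $c$. If $\ga$ had a zero at $c$, then $\rho$ would vanish along this divisor.
So $\ga$ has no zeros and has at most simple poles. Therefore, either $\Gamma$ is an elliptic curve and $\ga$ is regular, or $\Gamma=\PP^1$ and $\ga$ has exactly two poles. We take $G$ to be the complement of the poles and $\eta=\ga$.
\end{proof}

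\subsection{Feigin-Odesskii brackets}

Let $\xi$ be a stable bundle of rank $k$ and degree $n>k$ on an elliptic curve $C$, and assume that $\gcd(n,k+1)=1$. The bracket $\Pi=q_{n,k}(C)$ lives on $X=\PP\Ext^1(\xi,\OO_C)$.
For $\phi\in X$ we denote by $E_\phi$ the corresponding extension of $\xi$ by $\OO_C$. We will use the following facts.
\begin{itemize}
\item One has $\rk\Pi_\phi=n-\dim\End(E_\phi)$ (see \cite[Prop.\ 2.3]{HP}). Thus, $\Pi$ is degenerate exactly where $E_\phi$ is unstable. It is generically nondegenerate (see \cite[Prop.\ 2.5]{HP}).
\item The isomorphism class of $E_\phi$ is constant along the symplectic leaves (see \cite{FO95}).
\item The closure of the locus where $\Pi$ has corank $2$ is irreducible. It is birational to ${\mathbb A}^{n-3}\times C$, where the projection to $C$ sends $\phi$ to the destabilizing subbundle of $E_\phi$
(see \cite[Lem.\ 2.6 and the proof of Prop.\ 2.5]{HP}).
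\end{itemize}

\begin{prop}\label{FO-prop}
If $D$ is the degeneracy divisor of $q_{n,k}(C)$, then the pair $(\PP^{n-1},D)$ is log canonical. The bracket $q_{n,k}(C)$ is isogenous to $(\GG_m\times C)^{(n-1)/2}$.
\end{prop}

\begin{proof}
Translations by $C[n]$ preserve the isomorphism class of $\xi$, so they act on $X$ preserving $\Pi$. We claim that no $C[n]$-invariant subvariety $Z\sub D$ is rationally connected.
For general $\phi\in Z$ let $E'_\phi\sub E_\phi$ be the maximal destabilizing subbundle, and let $d>0$ be its degree. We have $d<n$.
Indeed, otherwise $E_\phi$ would have a stable quotient $Q$ of degree $\le0$. Since $\Hom(\xi,Q)=0$, the map $\OO_C\to Q$ would be nonzero, hence an isomorphism, and the extension would split.
Now $x\in C[n]$ changes $\det E'_\phi$ by $\pm d\cdot x$. So $\phi\mapsto\det E'_\phi$ is a nonconstant rational map $Z\dra\Pic^d(C)$, which proves the claim.

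Suppose that the log canonical threshold $\lambda$ of $D$ is less than $1$. Then $-(K_X+\lambda D)$ is ample. By \cite[Thms.\ 9.1, 11.1]{Fujino}, any two log canonical centers of $(X,\lambda D)$ meet, and their intersection is a union of centers.
So there is a unique minimal center $Z$, and it is $C[n]$-invariant. By subadjunction \cite[Thm.\ 4.1]{FG}, $Z$ is a klt log Fano variety, so it is rationally connected by \cite{Zhang}. This contradicts the claim.

Thus, $(X,D)$ is log canonical. In particular, $D$ is reduced, so $\Pi$ has corank $2$ at its generic points. By the facts recalled above, $D$ is irreducible and its leaves are parametrized by $C$.
Now we apply Proposition \ref{leaves-prop}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AV} E.~Amerik, M.~Verbitsky, {\it Rational curves on hyperk\"ahler manifolds}, IMRN (2015), no.\ 23.

\bibitem{Artin} M.~Artin, {\it Some problems on three-dimensional graded domains}, in {\it Representation theory and algebraic geometry}, Cambridge Univ.\ Press, 1997.

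\bibitem{Birkar} C.~Birkar, {\it Existence of log canonical flips and a special LMMP}, Publ.\ Math.\ IH\'ES 115 (2012), 325--368.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, {\it Existence of minimal models for varieties of log general type}, J.\ Amer.\ Math.\ Soc.\ 23 (2010), 405--468.

\bibitem{CT} J.-C.~Chen, H.-H.~Tseng, {\it Rational curves on Campana orbifolds}, arXiv:2611.15191.

\bibitem{Deligne} P.~Deligne, {\it Th\'eorie de Hodge II}, Publ.\ Math.\ IH\'ES 40 (1971), 5--57.

\bibitem{FO95} B.~Feigin, A.~Odesskii, {\it Vector bundles on an elliptic curve and Sklyanin algebras}, in {\it Topics in quantum groups and finite-type invariants}, 65--84, Amer.\ Math.\ Soc., 1998.

\bibitem{Fujino} O.~Fujino, {\it Fundamental theorems for the log minimal model program}, Publ.\ RIMS 47 (2011), 727--789.

\bibitem{FG} O.~Fujino, Y.~Gongyo, {\it On canonical bundle formulas and subadjunctions}, Michigan Math.\ J.\ 61 (2012), 255--264.

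\bibitem{Goto} R.~Goto, {\it Rozansky-Witten invariants of log symplectic manifolds}, Contemp.\ Math.\ 309 (2002), 69--84.

\bibitem{GKKP} D.~Greb, S.~Kebekus, S.~Kov\'acs, T.~Peternell, {\it Differential forms on log canonical spaces}, Publ.\ Math.\ IH\'ES 114 (2011), 87--169.

\bibitem{GHK} M.~Gross, P.~Hacking, S.~Keel, {\it Mirror symmetry for log Calabi-Yau surfaces I}, Publ.\ Math.\ IH\'ES 122 (2015), 65--168.

\bibitem{HP} Z.~Hua, A.~Polishchuk, {\it Elliptic bihamiltonian structures from relative shifted Poisson structures}, arXiv:2007.12351.

\bibitem{HP-Bos} Z.~Hua, A.~Polishchuk, {\it Bosonization of Feigin-Odesskii Poisson varieties}, arXiv:2306.14719.

\bibitem{JM} M.~Jonsson, M.~Musta\c{t}\u{a}, {\it Valuations and asymptotic invariants for sequences of ideals}, Ann.\ Inst.\ Fourier 62 (2012), 2145--2209.

\bibitem{Kebekus} S.~Kebekus, {\it Lines on contact manifolds}, J.\ Reine Angew.\ Math.\ 539 (2001), 167--177.

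\bibitem{Kollar-rat} J.~Koll\'ar, {\it Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Kollar-sing} J.~Koll\'ar, {\it Singularities of the minimal model program}, Cambridge Univ.\ Press, 2013.

\bibitem{MPS} M.~Matviichuk, B.~Pym, T.~Schedler, {\it A local Torelli theorem for log symplectic manifolds}, arXiv:2010.08692.

\bibitem{Odesskii} A.~Odesskii, {\it Elliptic algebras}, Russian Math.\ Surveys 57 (2002), 1127--1162.

\bibitem{OR} A.~Odesskii, V.~Rubtsov, {\it Integrable systems associated with elliptic algebras}, arXiv:math/0404159.

\bibitem{PR} A.~Polishchuk, E.~Rains, {\it Exceptional pairs on del Pezzo surfaces and spaces of compatible Feigin-Odesskii brackets}, arXiv:2407.19307.

\bibitem{Voisin} C.~Voisin, {\it Intrinsic pseudo-volume forms and $K$-correspondences}, in {\it The Fano Conference}, Univ.\ Torino, 2004.

\bibitem{Xu} Z.~Xu, {\it Free rational curves on singular Fano varieties}, arXiv:2611.30137.

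\bibitem{Zhang} Q.~Zhang, {\it Rational connectedness of log $\QQ$-Fano varieties}, J.\ Reine Angew.\ Math.\ 590 (2006), 131--142.

\end{thebibliography}

\end{document}
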